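\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
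\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{The Brauer--Manin obstruction over constant field extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colliot-Th\'el\`ene's conjecture predicts that the rational points of a smooth projective separably rationally connected variety over a global field are dense in its Brauer--Manin set. Over a global function field $\FF_q(B)$ it is open already for cubic surfaces.

We prove it up to extension of the constants, in every characteristic, for all geometrically retract rational varieties, and for separably rationally connected complete intersections of dimension at least $3$ and index at least $2$. On such a variety, an adelic point is orthogonal to the Brauer group if and only if it can be approximated, to any given order, by points over $\FF_{q^n}(B)$ for all sufficiently large $n$. There is no restriction on the bad fibres.
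\end{abstract}

\subjclass{14G12, 14M22, 14H10}
\keywords{Brauer--Manin obstruction, global function fields, spaces of sections, rationally connected varieties.}
\maketitle

\section{Introduction}

\subsection{The approximation theorem over $\FF_{q^n}(B)$.}
Let $B$ be a smooth projective geometrically connected curve over a finite field $\FF_q$ of characteristic $p$. Put $K=\FF_q(B)$ and $K_n=\FF_{q^n}(B)$. Let $X$ be a smooth projective $K$-variety which is geometrically integral and separably rationally connected (SRC).

\begin{conjecture}[Colliot-Th\'el\`ene; see \cite{CT} and {\cite[\S2.2]{LT}}]\label{conj}
The set $X(K)$ is dense in the set of adelic points orthogonal to $\Br(X)$.
\end{conjecture}

Results on rational points are confined to special classes of varieties. For instance, Tian \cite{Ti17} proved the Hasse principle for smooth cubic hypersurfaces of dimension at least $4$ if $p\ge7$, and for smooth intersections of two quadrics of dimension at least $3$ if $p$ is odd. The general theorems concern cycles rather than points, with $\ell$-adic coefficients for $\ell\ne p$; see Koll\'ar--Tian \cite{KT} and Tian--Xu \cite{TX}.

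Fix a projective model of $X$ over $B$. Call an adelic point $(x_v)$ \emph{eventually approximable} if, for every finite set $S$ of places and every $N$, there is an $n_0$ with the following property: for each $n\ge n_0$, some point of $X(K_n)$ is congruent to $x_v$ modulo $\fm_v^N$ at all places above each $v\in S$. This does not depend on the model. Write $\Br_1(X)=\ker(\Br X\to\Br X_{K^s})$.

\begin{theorem}\label{th:main}
Assume that the SRC variety $X_{\overline K}$ is
\begin{enumerate}
\item[(a)] retract rational, or
\item[(b)] a complete intersection in projective space, of dimension at least $3$ and Fano index at least $2$.
\end{enumerate}
Then the following conditions on an adelic point of $X$ are equivalent: it is orthogonal to $\Br(X)$; it is orthogonal to $\Br_1(X)$; it is eventually approximable.
\end{theorem}

Case (a) contains all del Pezzo surfaces, all geometrically rational conic bundles, and all smooth projective compactifications of torsors under connected reductive groups. In case (b) the condition on $\Br_1(X)$ is empty.

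\begin{corollary}
Let $X$ be as in Theorem \ref{th:main}, with nonempty Brauer--Manin set. Then $X(K_n)\neq\emptyset$ for all large $n$. In particular $X$ has a zero-cycle of degree exactly $1$, and it has a point over $k'(B)$ for every infinite algebraic extension $k'$ of $\FF_q$.
\end{corollary}

\begin{remark}
The theorem does not settle Conjecture \ref{conj} itself. The proof ends with the Lang--Weil estimate, which gives nothing for $n=1$. Nor does it treat all SRC varieties: it needs condition (R) below.
\end{remark}

\subsection{The method of sections.}
Points of $X(K_n)$ are $\FF_{q^n}$-points of the scheme of sections of a model. So it suffices to find a geometrically irreducible component of the scheme of sections with prescribed jets. This is the strategy of \cite{Ti17}. For rational curves on a fixed variety it goes back to Koll\'ar and Szab\'o \cite{KS}. We take from \cite{KS,KT} the idea of making components Galois invariant by attaching many rational curves.

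For a smooth projective SRC variety $Y$ over an algebraically closed field, let $G(Y)$ be the abelian group generated by the irreducible components of the scheme of very free curves $\PP^1\to Y$. The relations are $[E]=[E_1]+[E_2]$ whenever $E$ is a general smoothing of two very free curves $E_1,E_2$ glued at a point. Assumptions (a) and (b) are used only to prove that
\begin{equation}\tag{R}
\text{the degree map } G(X_{\overline K})\to\Hom(\Pic X_{\overline K},\ZZ)\text{ is bijective.}
\end{equation}

\subsection{Sections over an algebraically closed field.}
Over an algebraically closed field of constants, sections exist by Graber--Harris--Starr \cite{GHS} and de Jong--Starr \cite{dJS}. Over $\mathbb C$ one can also prescribe their jets; see Wu \cite{Wu}, who builds on the analytic method of Du--Guo--Xie \cite{DGX} and reports announced work of Starr and Tian on the SRC case. We reprove the existence statement over $\overline\FF_q$ along the way.

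What we need in addition is to \emph{connect} a section to its Frobenius conjugate while keeping the jets. This is possible on a finite cover of $B$. We then degenerate the cover, as in \cite{dJS}, to a curve containing a copy of $B$. In the limit the jets may be lost. We recover them by modifying the fibration along a divisor that is finite over a henselian parameter space. The principle that local deformations of a section globalise after attaching rational curves is due to Roth and Starr \cite{RS}.

\subsection{Proof of the approximation theorem.}
Section \ref{sec:def} shows that classes of sections extend uniquely from a special fibre to the generic fibre. Section \ref{sec:link} connects a section to its conjugate. In Section \ref{sec:comp} the discrepancy between their components is measured by an element of $G(X_{\overline K})$. In Section \ref{sec:appr} the Brauer--Manin condition kills that element.

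Throughout, $k=\overline\FF_q$, the Frobenius is $F$, and $\dim X>0$. A \emph{tree} is a map from a connected nodal curve of arithmetic genus $0$. We use the standard theory of free curves \cite[II.3, IV.3]{Ko96}, stable reduction for maps, and the following results.

\begin{enumerate}
\item[(Q1)] Let $Y$ be smooth, projective and SRC over an algebraically closed field. Any two points of $Y$ lie on a very free curve, and the velocities of the very free curves through a point span its tangent space. Rational curves span $N_1(Y)_\QQ$ \cite[IV.3]{Ko96}. Moreover $H^1(Y,\cO_Y)=0$ \cite{Go}. The group $\Pic Y$ is free of finite rank, since $Y$ is also simply connected and has no $1$-forms.
\item[(Q2)] \cite{KS,Ko04} Let $Y$ be smooth, projective and SRC over a field $L$, and let $y_0,y_1\in Y(L)$ be distinct. The $L$-scheme of very free curves with $0\mapsto y_0$ and $1\mapsto y_1$ has a geometrically irreducible component. (This is unaffected by purely inseparable extension of $L$.)
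\item[(Q3)] \cite{MB} Let $V$ be a smooth geometrically irreducible variety over a global field $L$. Let $U_v\subset V(L_v)$ be nonempty open sets, for $v$ in a finite set of places. Then there are a finite separable extension $L'/L$ in which these places split completely, and a point of $V(L')$ that lies in $U_v$ under every $L$-embedding $L'\to L_v$.
\end{enumerate}

\section{Deformation theorem}\label{sec:def}

Let $W$ be a normal irreducible $k$-variety, and let $\cC\to W$ be a flat projective family of connected nodal curves. Let $\cY\to\cC$ be a smooth separated algebraic space of finite type, with relative tangent bundle $T$. Let $\cC^\circ\subset\cC$ be an open subset that is smooth over $W$ and dense in every fibre. Assume that over $\cC^\circ$ the morphism $\cY\to\cC$ is projective with SRC fibres.

A \emph{family of sections} over a $W$-scheme $V$ is a section of $\cY$ over an open subset of $\cC_V$ that is dense in every fibre and contains the preimage of $\cC\setminus\cC^\circ$. By properness, each geometric point of $V$ gives a section over the whole fibre; these are the \emph{members} of the family. Two sections over the same geometric fibre are \emph{linked} if they are joined by a chain of families, on that fibre, with connected bases of finite type.

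Let $\Omega$ be an algebraic closure of $k(W)$. Let $\cQ$ be the set of linking classes of sections over $\cC_\Omega$, modulo $\operatorname{Aut}(\Omega/k(W))$. A section defined over an extension of $\Omega$ also has a class in $\cQ$, by spreading out.

\begin{theorem}\label{th:def}
To each pair $(w,f)$, where $w\in W(k)$ and $f$ is a section over $\cC_w$, one can attach $c(w,f)\in\cQ$ so that:
\begin{enumerate}
\item $c$ is constant on the members of a family with connected base of finite type over $k$;
\item if that base is irreducible and dominates $W$, the constant is the class of the generic member.
\end{enumerate}
Moreover, every pair $(w,f)$ is a member of a family as in \textup{(2)}.
\end{theorem}

\begin{proof}
A \emph{comb} over $w$ is a $\cC$-morphism $f\colon\Gamma\to\cY$, where $\Gamma$ is obtained from $\cC_w$ by attaching nodal curves of genus $0$ at points of $\cC_w^\circ$. These curves are contracted by $\Gamma\to\cC_w$. The restriction of $f$ to $\cC_w$ is the \emph{handle}. The handles of a family of combs form a family of sections. A \emph{tooth} is a very free curve in a fibre over $\cC^\circ$, attached at a smooth point of $\Gamma$. By freeness, a tooth follows any deformation of the comb, \'etale locally on the base.

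Combs form an algebraic stack $\fK$, lying over the stack $\fP$ of the curves $\Gamma\to\cC_w$. The morphism $\fP\to W$ is smooth. Indeed, every deformation of $\Gamma$ contracts to a deformation of $\cC_w$, and this map of smooth deformation spaces is surjective on tangent spaces. Obstructions for $\fK\to\fP$ lie in $H^1(\Gamma,f^*T)$. Call the comb \emph{unobstructed} if the obstruction map
\[
\kappa\colon T_{\fP_w,\Gamma}\longrightarrow H^1(\Gamma,f^*T)
\]
is surjective. Such combs form an open substack $\fK^{\rm un}$, which is smooth over $W$.

Since $W$ is normal, a connected component of $\fK^{\rm un}$ is irreducible and dominates $W$. Its fibre over $k(W)$ is therefore connected. The handles of the geometric points of that fibre have a single class in $\cQ$. This defines $c$ on unobstructed combs.

Attaching a tooth to an unobstructed comb leaves it unobstructed, by Lemma \ref{lm:teeth} below. It does not change $c$, since the tooth follows a deformation dominating $W$. By the same lemma any comb $\Gamma$ becomes unobstructed after attaching teeth, and we define $c(\Gamma)$ in this way. Two choices of teeth give the same value: compare each with a third choice attached at other points. Since teeth follow deformations, $c$ is locally constant in every family of combs.

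We claim that $c(\Gamma)$ depends only on the handle. Let $\tau_i$ be the trees of $\Gamma$, attached at nodes $n_i$. There is an exact sequence
\[
\bigoplus_i H^1(\tau_i,f^*T(-n_i))\to H^1(\Gamma,f^*T)\to H^1(\cC_w,f^*T)\to0 .
\]
Attach teeth to the $\tau_i$ and to the handle so that the classes of their nodes span the two outer terms. The substack on which the nodes $n_i$ persist is then smooth over $W$ at the new comb. So this comb lies in a family that dominates $W$ and keeps the $n_i$. Cutting off the trees at the $n_i$ gives a family with the same handles. It passes through the original handle with its teeth, which is unobstructed. This proves the claim.

To prove (1), we may assume that the base is a smooth curve. The family then has finitely many points of indeterminacy, all in $\cC^\circ$. By stable reduction, after a finite base change it is the family of handles of a family of combs. So (1) follows from the claim.

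For (2), shrink the base until the family is a morphism, and attach teeth on an \'etale neighbourhood of a closed point. The neighbourhood then maps to one component of $\fK^{\rm un}$, and its generic point maps to the generic fibre of that component. For the last assertion, take a smooth chart of $\fK^{\rm un}$.
\end{proof}

\begin{lemma}\label{lm:teeth}
Let $f\colon\Gamma\to\cY$ be a comb, or a tree in a smooth projective SRC variety. Let $P$ be a finite set of smooth points of $\Gamma$, and consider deformations fixing $f|_P$. Attaching teeth away from $P$ does not change $H^1(\Gamma,f^*T(-P))$. One can attach finitely many teeth, away from any given finite set, so that the obstruction classes of the smoothings of the new nodes span this space. In particular, after attaching suitable teeth:
\begin{enumerate}
\item a comb is unobstructed, and stays so when more teeth are attached;
\item if $W$ is a point and $\cC$ is smooth, the general deformation of a comb is a section, and these sections cover a dense subset of $\cY$;
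\item a tree with a marked smooth point is a smooth point of the stack of trees, and it deforms to a very free curve with the image of the marked point fixed.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the computation of \cite[\S2]{GHS}. The first assertion holds because $H^1(E,f^*T(-1))=0$ for a tooth $E$.

Let $x$ and $y$ be coordinates at the new node on $\Gamma$ and on $E$, and let $\xi$ be the velocity of $E$ there. In relative \'etale coordinates on the target, $f$ extends to the smoothing $xy=\epsilon$ as $f(x,0)+f(0,y)-f(0,0)$. On $\Gamma$ minus the node this equals $f(x,0)+\epsilon\xi/x$ to first order. So the obstruction class is that of the principal part $\xi/x$.

A section of $f^*T^\vee(P)\otimes\omega_\Gamma$ orthogonal to all these classes vanishes on a dense set, by (Q1). By Serre duality the classes span. This gives (1).

For (2) let $P$ be one point of the handle. For (3) let $P$ consist of the marked point and one other point. Attach two disjoint spanning sets of teeth. The deformations fixing $f|_P$ are then unobstructed, and evaluation at $P$ is smooth. Every node can be smoothed to first order, compensating with a set of teeth to which it does not belong. So the general deformation has no nodes. In (3) its domain is a line with two marked points, which is rigid. Surjectivity of the obstruction map then means $H^1(\PP^1,f^*T(-2))=0$.
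\end{proof}

\section{Linking theorem}\label{sec:link}

A \emph{polydisc model} of $X$ consists of a projective flat model $\cX\to B$, a nonempty finite set $\Sigma$ of closed points of $B$, and an open subset $\cY\subset\cX$ smooth over $B$. We require that $\cY=\cX$ over $B^\circ=B\setminus\Sigma$, with SRC fibres there, and that the fibres of $\cY$ over $\Sigma$ be affine spaces.

For $b\in\Sigma$ write $\cO_b$ for the complete local ring, $K_b$ for its fraction field, and $t$ for a uniformiser. The completion of $\cY$ along its fibre over $b$ is $\operatorname{Spf}\cO_b\langle u_1,\dots,u_{\dim X}\rangle$. Its generic fibre is a closed polydisc in $X_{K_b}$.

Given points $x_b\in X(K_b)$, there are such models with arbitrarily small polydiscs around the $x_b$. To obtain them, blow up repeatedly the point where $x_b$ meets the fibre. By N\'eron smoothening, $x_b$ eventually passes through the smooth locus. The next blow-up produces an affine space, and each further one multiplies the radius by $|t|$.

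We use the notions of Section \ref{sec:def} for $\cY_k\to B_k$ and for its pull-backs. The open set $\cC^\circ$ is the set of smooth points over $B^\circ$. Let $Q$ be the set of linking classes of sections of $\cY_k$.

\begin{theorem}\label{th:link}
For every polydisc model, $\cY_k$ has a section $\sigma$ that is linked to $F\sigma$.
\end{theorem}

\begin{proof}
We first show that sections exist. By (Q3) there are a connected smooth cover $g\colon C\to B_k$, \'etale over $\Sigma$, and a $B$-morphism $C\to\cY$. Let $C'$ be the curve of Lemma \ref{lm:cover} below. By (Q1) the morphism extends to $C'$. So $\cY_k$ has a section.

Take $M$ as in Lemma \ref{lm:bridge} below, with points $h_b\in M(K_b)$ such that $h_b(0)\in\cY(\cO_b)$ for $b\in\Sigma$. Embed $\cX$ in $\PP^r_B$. Call a curve \emph{small} if it is given by a polynomial vector $z(s)$ with $z(0)$ primitive, $z(s)\equiv z(0)\pmod t$, and $z(0)$ reducing to a point of $\cY$. This is an open condition, and a small curve extends to a morphism $\A^1_{\cO_b}\to\cY$.

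After rescaling $s$, the curve $h_b$ is small. After a perturbation, $(h_b(0),h_b(1))$ lies in a dense open set $O\subset X\times X$ over which $(\ev_0,\ev_1)$ has geometrically irreducible fibres. This map is smooth. Hence it has an analytic section, consisting of small curves, over a product of polydiscs around $h_b(0)$ and $h_b(1)$ contained in $O$. We may assume that these polydiscs come from polydisc models $\cY'$ and $\cY''$ over $\FF_q$ mapping to $\cY$.

Both $\cY'_k$ and $\cY''_k$ have sections, by the first paragraph. We claim that any section $\sigma$ of $\cY'_k$ is linked in $\cY_k$ to any section $\sigma''$ of $\cY''_k$. Applying this to $\sigma$ and to $F\sigma$ proves the theorem.

The fibre $M_{\sigma,\sigma''}$ is smooth and geometrically irreducible over some $K_n$. It contains small curves at all places above $\Sigma$. By (Q3) there are a connected smooth cover $g\colon C\to B_k$, \'etale over $\Sigma$, and a rational map $x\mapsto h_x$ from $C$ to $M_{\sigma,\sigma''}$ that is small at all points above $\Sigma$. Choose a finite set $\Sigma'\supset\Sigma$ outside which this map is regular and $M_{\sigma,\sigma''}$ spreads out with irreducible fibres $M_b$.

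Take $C'$ from Lemma \ref{lm:cover}. Consider one of its chains, joining $x$ to $x'$ over $b$. Choose a coordinate $u$ on each of its two lines, so that the lines meet at $u=0$ and meet $C$ at $u=1$. We now perform three moves, on all chains at once.
\begin{enumerate}
\item For $s\in\A^1$, map $C$ by $x\mapsto h_x(s)$, and map the two lines by $h_x(su)$ and $h_{x'}(su)$. At $s=0$ this is the pull-back of $\sigma$. At $s=1$ it is $\sigma''$ on $C$, and $h_x,h_{x'}$ on the lines.
\item Move $h_{x'}$ to $h_x$ inside the irreducible variety $M_b$.
\item Map both lines by $h_x(s+(1-s)u)$, for $s\in\A^1$. At $s=1$ we reach the pull-back of $\sigma''$.
\end{enumerate}
Each of these is a family of sections, since it is regular at the nodes and above $\Sigma$. So $\sigma$ and $\sigma''$ are linked on $C'$, and hence on $B_k$.
\end{proof}

\begin{lemma}\label{lm:bridge}
The $K$-scheme of very free curves on $X$ has an irreducible component $M$ such that $(\ev_0,\ev_1)\colon M\to X\times X$ has geometrically irreducible generic fibre. Given nonempty open sets $U_v\subset X(K_v)$ for finitely many $v$, one can choose $M$ so that $\ev_0(M(K_v))$ meets each $U_v$.
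\end{lemma}

\begin{proof}
Applying (Q2) over $K(X\times X)$ gives a component $M_1$ with the first property. Choose $x_v\in U_v$ in the open set $\ev_0(M_1)$. The fibre of $\ev_0$ over $x_v$ is smooth. So for some $m$ it has a point over an \'etale $K_v$-algebra of degree $m$, for each $v$.

Consider the trees made of a constant line with $m$ curves of $M_1$ attached at their points $0$. They form a geometrically irreducible family. Mark a point $p_0$ on the constant line, and the point $p_1=1$ on the first attached curve. Then $H^1(f^*T_X(-p_0-p_1))=0$, so evaluation at $(p_0,p_1)$ is smooth at these trees. Those lying over the generic point of $X\times X$ again form a geometrically irreducible family. Hence the smoothings of these trees form a component $M$ with the first property.

Attaching conjugate curves at conjugate points gives such a tree over $K_v$ at $x_v$. By the implicit function theorem it can be smoothed over $K_v$ with the image of $p_0$ fixed, as in \cite{Ko99}.
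\end{proof}

\begin{lemma}\label{lm:cover}
Let $g\colon C\to B_k$ be a finite morphism from a smooth connected curve, \'etale over $\Sigma$. Let $\Sigma'\supset\Sigma$ be finite. There is a nodal curve $C'\to B_k$, obtained from $C$ by joining some pairs of points in fibres outside $\Sigma'$ by chains of two contracted lines, such that:
\begin{enumerate}
\item if $\cY$ has a section over $C'$, then it has one over $B_k$;
\item two sections over $B_k$ whose pull-backs to $C'$ are linked are themselves linked.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the pencil of \cite{dJS}. Let $d=\deg g$, and add the branch points to $\Sigma'$. Let $y\colon C\to\PP^1$ be a general pencil in a sufficiently ample linear system. Then $(g,y)$ is a closed immersion over a neighbourhood of $\Sigma'$, and its image $\overline C\subset B_k\times\PP^1$ has only nodes. Indeed, a triple point or a tangency imposes two conditions on $y$, at points moving in a one-dimensional family.

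Let $\Phi_0\in H^0(B_k,L)\otimes H^0(\PP^1,\cO(d))$ be an equation of $\overline C$. For general constants $c_0,\dots,c_d$ put
\[
\Phi_\infty=\Phi_0(\cdot,c_0)\prod_{j=1}^d(y-c_j),\qquad
\cD=\{\Phi_0+\lambda\Phi_\infty=0\}\longrightarrow\PP^1_\lambda .
\]
The fibre at $\infty$ contains $B_1=B_k\times\{c_1\}$. The projection $\cD\to B_k\times\PP^1_\lambda$ is \'etale at the points of $B_1$ above $\Sigma$.

Since $\Phi_\infty$ does not vanish at the nodes of $\overline C$, the family has local equation $x_1x_2=\lambda$ there. Substitute $\lambda=\mu^3$ and take the minimal resolution. Near $\mu=0$ this is a family of nodal curves with smooth generic fibre $\cD_\Omega$, where $\Omega=\overline{k(\lambda)}$. Let $C'$ be its special fibre. We apply Theorem \ref{th:def} to this family.

Under the hypothesis of (1), we obtain a section over $\cD_\Omega$. It is defined over the function field of a smooth projective curve $W\to\PP^1_\lambda$. Lemma \ref{lm:spec} below then gives an element of $Q$.

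For (2), let $\sigma,\sigma'$ be the two sections. By Theorem \ref{th:def} their pull-backs to $\cD_\Omega$ have Galois conjugate linking classes. Both pull-backs are Galois invariant, so they are linked. Choose a chain of families joining them, over smooth connected $\Omega$-curves $S_1,\dots,S_m$. Let $\phi_{j-1}$ and $\phi_j$ be the chosen members over $S_j$. All these data are defined over the function field of a smooth projective curve $W_0\to\PP^1_\lambda$. Fix $w_0\in W_0$ above $\infty$.

Let $W_j\to W_0$ be a normal projective surface whose generic fibre is the completion of $S_j$. Its fibres are connected. The family gives a rational map to $\cX$ from the locus in $\cD_{W_j}$ that is smooth over $W_j$. After blowing up a finite subscheme of $W_j$ and normalising, the closure of its graph is flat over $W_j$. That closure is then finite over the generic point of each $B_1\times\{w\}$, for $w$ above $\infty$. By normality the rational map is defined at these points.

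Lemma \ref{lm:spec} now applies to $W_j$ and gives $c_{\phi_{j-1}}(w_0)=c_{\phi_j}(w_0)$. Therefore $[\sigma]=c_{\phi_0}(w_0)=c_{\phi_m}(w_0)=[\sigma']$ in $Q$.
\end{proof}

\begin{lemma}\label{lm:spec}\label{lm:spec}
Let $W$ be a normal variety dominating $\PP^1_\lambda$, with reduced fibre $W_\infty$. Let $\phi$ be a section of $\cY$ over the generic fibre of $\cD_W$. Assume that the rational map $\phi\colon\cD_W\dashrightarrow\cX$ is defined at the generic point of $B_1\times\{w\}$ for every $w\in W_\infty(k)$. Then there is a function $c_\phi\colon W_\infty(k)\to Q$, constant on connected components, such that:
\begin{enumerate}
\item if $\phi$ is the pull-back of a section $\sigma$ of $\cY_k$, then $c_\phi=[\sigma]$;
\item let $W_0\to W$ be a map from a smooth curve dominating $\PP^1_\lambda$, and suppose that $\phi$ is defined, with values in $\cY$, at the points above $\Sigma$ of the generic fibre of $\cD_{W_0}$; then $c_{\phi|W_0}$ is the pull-back of $c_\phi$.
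\end{enumerate}
\end{lemma}

\begin{proof}
Restricting $\phi$ to $B_1\times\{w\}$ gives a section $f_w$ of $\cX$, which need not lie in $\cY$. We construct a new target for it.

\emph{Step 1: a smooth chart around $\phi$.}
Fix $w$ and $b\in\Sigma(k)$, and let $R$ be the henselisation of $B_k\times W$ at $(b,w)$. It is also the henselisation of $\cD_W$ at the corresponding point of $B_1$. Let $\eta$ be the prime ideal $\fm_wR$. By assumption $\phi\in\cX(R_\eta)$.

Choose an affine chart of $\PP^r$ containing $\phi(\eta)$, with coordinates $\zeta$. Choose polynomials $\psi,e_1,\dots,e_c$ in $\zeta$ over $k(B)$ such that $\psi(\phi(\eta))\ne0$ and such that, where $\psi\neq0$, the variety $X$ is defined by the $e_j$ with one $c\times c$ Jacobian minor invertible. Write $\phi=z\in R_\eta^r$. There are an element $h\in tR\setminus\eta$ and a matrix $P\in\mathrm{GL}_r(R[1/h])$ with
\[
z\in R[1/h]^r,\qquad \psi(z)\in R[1/h]^\times,\qquad De(z)\,P=(1_c\ \ 0).
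\]
Substitute $\zeta=z+h^NPu$. For some $a$ independent of $N$, Taylor's formula gives
\[
h^{-N}e_j(\zeta)\in u_j+h^{N-a}R[u],\qquad
\psi(\zeta)/\psi(z)\in1+h^{N-a}R[u],\qquad
\zeta-z\in h^{N-a}R[u]^r .
\]
For $N>a$ put
\[
\cV=\Spec R\bigl[u,\psi(z)/\psi(\zeta)\bigr]/\bigl(h^{-N}e_1(\zeta),\dots,h^{-N}e_c(\zeta)\bigr).
\]
Then $\cV[1/h]$ is an open subset of $X_{R[1/h]}$. The Jacobian criterion along $h=0$ shows that $\cV$ is smooth over $R$. The map $\phi$ becomes the section $u=0$.

We record one property of this chart.
\begin{quote}
$(*)$ If $\phi$ is regular at a point of $\{t=0\}\subset\Spec R$, then $\cV\dashrightarrow\cX$ is regular along the fibre over that point, and takes the same value as $\phi$.
\end{quote}
Indeed, put $z_0=1$. At such a point the fractional ideal $(z_0,\dots,z_r)$ is generated by some $z_j$. Then $1/z_j$ is regular, and $\zeta_i/z_j\equiv z_i/z_j\pmod t$.

\emph{Step 2: gluing.}
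The ring $R/h$ is finite over the henselisation $\cO^h_{W,w}$, because $h$ is nonzero on the closed fibre. Its spectrum maps isomorphically onto a closed subscheme of $B_k\times\Spec\cO^h_{W,w}$, of which $\Spec R$ is a pro-\'etale neighbourhood. This is the henselian form of Gabber's presentation argument, as in \cite[\S2]{Dr}. Let $Z$ be the disjoint union of these subschemes for $b\in\Sigma(k)$.

Spread everything out over a connected \'etale neighbourhood $W'$ of $w$. Then $Z$ is finite over $W'$ and contains $\Sigma\times W'$. By Nisnevich descent, the schemes $\cV\cup X_{R[1/h]}$ glue with $\cX$ over the complement of $Z$. We obtain a smooth separated algebraic space
\[
\cY^\sharp\longrightarrow B_k\times W'.
\]
It satisfies the assumptions of Section \ref{sec:def}, with $\cC^\circ$ the complement of $Z$. The sections $f_{w'}$, for $w'\in W'_\infty$, form a family of sections of $\cY^\sharp$; near $Z$ it is the section $u=0$.

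Let $W'^\circ$ be the dense open set over which $\phi$ is regular, with values in $\cY$, at the points above $\Sigma$ on the chosen sheets. By $(*)$, families of sections of $\cY^\sharp$ over $W'^\circ$ give families of sections of $\cY$. In particular, spreading out maps $\cQ$ to $Q$. So Theorem \ref{th:def} yields a function $c^\sharp(w',f)\in Q$ that is constant in connected families. By part (2) of that theorem,
\begin{equation}\label{eq:good}
c^\sharp(w',f)=[f]\qquad\text{for }w'\in W'^\circ(k).
\end{equation}
Define $c_\phi(w)=c^\sharp(w,f_w)$.

\emph{Step 3: independence of the choices.}
Given two charts $\cV_1,\cV_2$, choose a third one $\cV_3$ with $h$ divisible by $h_1h_2$ and with $\cV_3[1/h]$ contained in both $\cV_i[1/h]$. The generators of the $R$-algebras $\cO(\cV_i)$ are regular on $\cV_3[1/h]$, and their values at $u=0$ lie in $R$. By Taylor's formula they are regular on $\cV_3$ once $N$ is large. This gives morphisms $\cY_3^\sharp\to\cY_i^\sharp$ that are generically the identity. A dominating family through $(w,f_w)$ for $\cY_3^\sharp$ is then one for each $\cY_i^\sharp$, with the same generic member. So the values agree.

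Now let $w'\in W'_\infty(k)$ be another point. The data of Step 1 are also admissible at the points $(b,w')$. Over $\cO^h_{W',w'}$, the space $\cY^\sharp$ differs from the one built from these data only along the components of $Z$ that miss $\Sigma$. A family of sections of the former is a family of sections of the latter, since no regularity is required there. Hence $c_\phi(w')=c^\sharp(w',f_{w'})$, and $c_\phi$ is locally constant.

\emph{Step 4: the two properties.}
In (1), the constant family $\sigma$ dominates $W'$, so $c_\phi=[\sigma]$. In (2), the data of Step 1 pull back to admissible data for $\phi|W_0$. Take a family through $f_w$ that dominates $W_0$. Its general member has class $c_{\phi|W_0}$ and lies over $W'^\circ$. By \eqref{eq:good} this class is also $c^\sharp(w,f_w)$.
\end{proof}

\section{Component theorem}\label{sec:comp}

Fix a polydisc model, and consider combs for $\cY_k\to B_k$. Let $A$ be the group of coinvariants of $G(X_{\overline K})$ under $\Gal(K^s/k(B))$. The Frobenius acts on $A$.

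Let $\mathsf V$ be the set of irreducible components of the scheme of very free curves in the fibres over $B^\circ_k$. This scheme is smooth over $B_k^\circ$. So $\mathsf V$ is the set of $\Gal(K^s/k(B))$-orbits of generators of $G(X_{\overline K})$, and $A$ is the quotient of $\ZZ^{(\mathsf V)}$ by the gluing relations. In particular each tooth $E$ has a class $[E]\in A$.

\begin{theorem}\label{th:comp}
There are a set $\cT$, with compatible actions of $A$ and $F$, and an $F$-equivariant map $\Gamma\mapsto[\Gamma]$ from combs to $\cT$, with the following properties.
\begin{enumerate}
\item The classes of linked sections lie in the same $A$-orbit.
\item Let $\chi$ be a homomorphism from $A$ to an abelian group. Let $\delta$ be a function on combs, constant in connected families, with $\delta(\Gamma\cup E)=\delta(\Gamma)+\chi([E])$ for every tooth $E$. If $[\Gamma']=a+[\Gamma]$, then $\delta(\Gamma')=\delta(\Gamma)+\chi(a)$.
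\item If $F$ has a fixed point in $\cT$, then the $\FF_q$-scheme of sections of $\cY$ has a geometrically irreducible component.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $I$ be the set of components of $\fK^{\rm un}$ whose general member is a section, and whose sections cover a dense subset of $\cY_k$. Call the combs in these components \emph{good}. An unobstructed section has $H^1(B_k,\sigma^*T)=0$. It follows that a good comb with a tooth attached is good. By Lemma \ref{lm:teeth}, any comb becomes good after attaching teeth.

\emph{Operators on $I$.}
Take $M$ from Lemma \ref{lm:bridge}. It determines an $F$-invariant element of $\mathsf V$, whose curves we call \emph{bridges}. For $i\in I$ and $v\in\mathsf V$, consider the combs $\sigma\cup h\cup E$. Here $\sigma\in i$ is a section, $E\in v$ lies over some $b\in B_k^\circ$, and $h$ is a bridge from $\sigma(b)$ to $E(0)$.

The pairs $(\sigma,E)$ form an irreducible variety that dominates $\cX\times_B\cX$ over $B^\circ$. The triples are smooth over it, with geometrically irreducible generic fibre. So these combs lie in a single component $a_v(i)\in I$. In the same way the combs $\sigma\cup h$ lie in a single component $e(i)$.

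The operators $e$ and $a_v$ commute. Indeed, both composites of two of them contain the combs obtained by making the two attachments at different points of a section. Let $\cT$ be the localisation of $I$ at the free commutative monoid $\mathsf N$ on these operators. Thus $i,i'\in I$ have the same image in $\cT$ if and only if $ni=ni'$ for some $n\in\mathsf N$. Let $v\in\mathsf V$ act on $\cT$ by $e^{-1}a_v$, and write this action additively.

\emph{Attaching a tooth.}
Let $\Gamma$ be a comb in $i$, let $E\in v$ be a tooth, and let $i'$ be the component of $\Gamma\cup E$. We claim that
\begin{equation}\label{eq:tooth}
e(i')=a_v(i).
\end{equation}
Since $E$ follows deformations, we may assume that $\Gamma=\sigma$ is a general section and that $E$ is attached at a general point $b$. Choose a bridge $h$ through $\sigma(b)$. Attach a constant line to $\sigma$ at $b$, and attach both $E$ and $h$ to this line. The resulting comb has $H^1(f^*T)=0$. So it is unobstructed, and its nodes can be smoothed independently.

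Smoothing the node between the constant line and the handle puts $E$ and $h$ on the handle; this comb lies in $e(i')$. Smoothing instead the node between the constant line and $h$ puts $E$ on the bridge; this comb lies in $a_v(i)$. This proves \eqref{eq:tooth}.

Consider a gluing relation $v=v_1+v_2$. A tree $E_1\cup E_2$ realising it is free, so it can be moved to meet a general section of $i$ at a point of $E_1$. It can then be smoothed with that point fixed. Applying \eqref{eq:tooth} before and after the smoothing shows that the relation acts trivially. So $A$ acts on $\cT$, compatibly with $F$.

\emph{Classes of combs.}
Given a comb $\Gamma$, attach teeth $E_1,\dots,E_m$ to obtain a good comb, say in $i$. Put $[\Gamma]=-\sum[E_j]+i$. By \eqref{eq:tooth} this is independent of the teeth. It is $F$-equivariant and locally constant in families, and $[\Gamma\cup E]=[E]+[\Gamma]$.

By Lemma \ref{lm:teeth}(3), after attaching teeth each tree of $\Gamma$ deforms to a single tooth, while the handle stays fixed. So $[\Gamma]$ lies in the $A$-orbit of the class of its handle. Together with stable reduction, this proves (1).

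In (2), $\delta$ induces a function on $I$. The operators $e$ and $a_v$ increase it by $\chi([h])$ and by $\chi([h]+v)$, where $h$ is a bridge. So it extends to a $\chi$-equivariant function on $\cT$, whose value at $[\Gamma]$ is $\delta(\Gamma)$.

For (3), note that $F$ has finite orbits on $\mathsf N$. So every element of $\mathsf N$ divides an $F$-invariant one. Write the fixed point as $n^{-1}i$ with $Fn=n$. Then $n'i=n'Fi$ for some $n'$ with $Fn'=n'$. Hence the component $n'i$ is stable under $F$. Its open subset of sections descends to a geometrically irreducible open subscheme of the $\FF_q$-scheme of sections.
\end{proof}

\section{Approximation theorem}\label{sec:appr}

Theorem \ref{th:main} follows from the next theorem and Lemma \ref{lm:R} below.

\begin{theorem}\label{th:appr}
Let $X$ be a smooth projective SRC variety over $K$. An eventually approximable adelic point is orthogonal to $\Br(X)$. If $X$ satisfies \textup{(R)}, then every adelic point orthogonal to $\Br_1(X)$ is eventually approximable.
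\end{theorem}

\begin{proof}
Fix an adelic point $(x_v)$. By Gabber's theorem, every class in $\Br(X)$ is represented by an Azumaya algebra $\cA$. Say that a polydisc model around $(x_b)_{b\in\Sigma}$ is \emph{adapted} to $\cA$ if two conditions hold. First, $\cA$ extends to an Azumaya algebra on $\cX$ over $B^\circ$. Second, on the polydisc at each $b\in\Sigma$ it is isomorphic to the constant algebra $\cA(x_b)$. The scheme of such isomorphisms is smooth over $X_{K_b}$. So the model is adapted once $\Sigma$ is large and the polydiscs are small.

For an adapted model, $\cA$ has invariant $0$ at all local points outside $\Sigma$. Suppose that $\cY$ has a section over $\FF_{q^n}$. The reciprocity law for $K_n$ then gives $n\sum_{b\in\Sigma}\inv_b\cA(x_b)=0$. Taking two consecutive values of $n$ proves the first assertion.

Now assume (R), and let $(x_v)$ be orthogonal to $\Br_1(X)$. Put $\Pi=\Gal(K^s/K)$ and $\Lambda=\Pic X_{K^s}$. By (Q1), $\Lambda$ is a lattice and equals $\Pic X_{\overline K}$. By (R),
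\[
\Hom\bigl(A/(F-1)A,\ \QQ/\ZZ\bigr)=(\Lambda\otimes\QQ/\ZZ)^\Pi ,
\]
and there is an exact sequence
\[
\Pic(X)\otimes\QQ\to(\Lambda\otimes\QQ/\ZZ)^\Pi\to H^1(\Pi,\Lambda)\to0 .
\]
The last group is finite. The Hochschild--Serre map $\Br_1(X)\to H^1(\Pi,\Lambda)$ is onto, because $H^3(K,\mathbb G_m)=0$.

Let $\cA$ be an Azumaya algebra of degree $m$ with $\cA_{K^s}=\End(V)$. Then $\chi_\cA=\frac1m\det V$ is an invariant element of $\Lambda\otimes\QQ/\ZZ$. Writing $\gamma V\cong V\otimes L_\gamma$ for $\gamma\in\Pi$, its coboundary is the cocycle $(L_\gamma)$. Up to sign this is the image of $\cA$ in $H^1(\Pi,\Lambda)$. So the characters of $A/(F-1)A$ are generated by $\Pic(X)\otimes\QQ$ and finitely many $\chi_\cA$.

Given $S$ and $N$, choose a polydisc model that is adapted to these finitely many algebras, has $\Sigma\supset S$, and has polydiscs small enough to force the congruences modulo $\fm_v^N$. By Theorems \ref{th:link} and \ref{th:comp}(1), there are a section $\sigma$ and an element $o\in A$ with
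\[
[F\sigma]=o+[\sigma].
\]
We show that all the above characters vanish on $o$.

Let $L\in\Pic(X)$, and extend it to the regular scheme $\cY$. Apply Theorem \ref{th:comp}(2) to $\delta(\Gamma)=\deg_\Gamma L$. Since $\delta(F\sigma)=\delta(\sigma)$, we get $L\cdot o=0$.

Let $\cA$ be one of the chosen algebras, of degree $m$. For each point $\bar b\in\Sigma(k)$ above $b$, the algebra $\cA(x_b)\otimes_{K_b}k((t))$ is split. Choose in it a maximal order $\mathfrak o_{\bar b}\cong M_m(k[[t]])$. Formal gluing along the polydiscs extends $\cA$ to an Azumaya algebra $\cA_{\mathfrak o}$ on $\cY_k$. Its pull-back to a comb has the form $\End(V_\Gamma)$, by Tsen's theorem. Put
\[
\delta_{\mathfrak o}(\Gamma)=\tfrac1m\deg V_\Gamma\in\QQ/\ZZ .
\]
Since $H^2(\Gamma,\cO)=0$, the bundle $V_\Gamma$ follows any deformation of $\End(V_\Gamma)$. So $\delta_{\mathfrak o}$ is constant in connected families. For the same reason, attaching a tooth $E$ adds $\chi_\cA([E])$.

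By transport of structure, $\delta_{F\mathfrak o}(F\sigma)=\delta_{\mathfrak o}(\sigma)$. Write $(F\mathfrak o)_{\bar b}=\gamma_{\bar b}\,\mathfrak o_{\bar b}\,\gamma_{\bar b}^{-1}$. Passing from $\mathfrak o$ to $F\mathfrak o$ changes the lattice of $V_\Gamma$ at $\bar b$ by $\gamma_{\bar b}$. Therefore
\[
\delta_{F\mathfrak o}-\delta_{\mathfrak o}
=\pm\sum_{\bar b\in\Sigma(k)}\tfrac1m\ord\det\gamma_{\bar b}
=\pm\sum_{b\in\Sigma}\inv_b\cA(x_b)=0 .
\]
For the middle equality, the sum over the points above $b$ telescopes to the corresponding term for $F^{\deg b}$ at one of them. That term is the usual expression of the local invariant through the action of the local Frobenius. Thus $\delta_{\mathfrak o}(F\sigma)=\delta_{\mathfrak o}(\sigma)$, and Theorem \ref{th:comp}(2) gives $\chi_\cA(o)=0$.

It follows that $o=a-Fa$ for some $a\in A$. Then $a+[\sigma]$ is fixed by $F$. By Theorem \ref{th:comp}(3) and the Lang--Weil estimate, $\cY$ has a section over $\FF_{q^n}$ for every large $n$.
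\end{proof}

\begin{lemma}\label{lm:R}
Let $Y$ be a smooth projective SRC variety over an algebraically closed field, satisfying \textup{(a)} or \textup{(b)} of Theorem \ref{th:main}. Then $G(Y)\to\Hom(\Pic Y,\ZZ)$ is bijective.
\end{lemma}

\begin{proof}
Every tree $\tau$ in $Y$ has a class in $G(Y)$. To define it, attach teeth as in Lemma \ref{lm:teeth}(3), take the class of the smoothing, and subtract the classes of the teeth. By the gluing relations this does not depend on the teeth. It is therefore locally constant in families, and it vanishes on constant maps. It is also additive over components: cut $\tau$ at a node, and smooth the two halves with the image of the node fixed.

(a) Let $U\xrightarrow{\iota}V\xrightarrow{\rho}U$ be a retraction, with $U\subset Y$ and $V\subset\A^N$ nonempty and open. Fix $u_0\in U$. The rational map
\[
H(u,s)=\rho\bigl(\iota(u_0)+s(\iota(u)-\iota(u_0))\bigr)
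\]
from $Y\times\A^1$ to $Y$ is regular along $U\times\{0,1\}$. It is constant at $s=0$ and is the identity at $s=1$. Let $D_1,\dots,D_l$ be the divisorial components of $Y\setminus U$.

Fix $i$ and $s_0\in\{0,1\}$, and let $t_i$ be a local equation of $D_i$. The local ring at the generic point of $D_i\times\{s_0\}$ is regular of dimension $2$. In it, write $H=(z_0:\dots:z_r)$ without common factor. The ideal of the $z_j$ contains $(t_i,s-s_0)^c$, for a number $c\geq1$ that we choose independent of $i$ and $s_0$. This remains true along a dense open subset $D_i^\circ$ of the smooth locus of $D_i$.

Let $f$ be a general curve in a component whose general member has $H^1(\PP^1,f^*T_Y(-c-2))=0$. Such components generate $G(Y)$: multiple covers provide one of them, and gluing any very free curve to such a curve gives another. By a dimension count, $f$ meets $Y\setminus U$ only in the $D_i^\circ$, transversally, and with general $c$-jets.

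Apply stable reduction to $(x,s)\mapsto H(f(x),s)$ at $s=0$ and at $s=1$. Trees appear only at the points of $f^{-1}(Y\setminus U)$. Comparing the two limits gives
\[
[f]=\sum_{x\in f^{-1}(Y\setminus U)}\bigl([\tau_{x,0}]-[\tau_{x,1}]\bigr),
\]
where $\tau_{x,s_0}$ is the tree over $(x,s_0)$.

This tree depends only on the $c$-jet of $f$ at $x$. Indeed, the ideal $\mathfrak a$ generated by the pulled-back $z_j$ contains $\fm^c$. Changing $f$ modulo $x^{c+1}$ changes the $z_j$ by elements of $\fm\mathfrak a$. This alters neither $\mathfrak a$ nor the map on the exceptional curves of a modification on which $\mathfrak a$ is invertible.

Spreading out the stable reduction shows that $[\tau_{x,0}]-[\tau_{x,1}]$ is generically constant on the irreducible variety of $c$-jets transversal to $D_i^\circ$. Call its generic value $\beta_i$. Then
\[
[f]=\sum_i(D_i\cdot f)\,\beta_i .
\]
So the degree map is a split injection. Its image has finite index by (Q1), and hence it is bijective.

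(b) We follow an argument of Tian and Zong \cite{TZ}. Let $Y\subset\PP^n$ have dimension $m$, multidegree $(d_j)$ and index $i$. Let $f$ be a rational curve of degree $e\ge2$. The tuples of binary forms of degree $e$ that satisfy the equations of $Y$ form a closed set $Y_e\subset\PP^{(n+1)(e+1)-1}$. It is defined by $\sum(d_je+1)$ equations, so its expected dimension is $ei+m$.

By Grothendieck's connectedness theorem \cite[XIII]{SGA2}, $Y_e$ stays connected after removing a closed set of dimension less than $ei+m-1$. The tuples defining constant maps form a closed set of dimension $e+m<ei+m-1$. Its complement contains $f$, and also a line multiplied by a form of degree $e-1$.

Join these two points by a chain of curves in the complement, and stop at the first curve that contains a tuple with a common factor. Stable reduction there expresses $[f]$ as a sum of classes of curves of smaller degree. By induction, lines generate $G(Y)$. Since $m\ge3$ and $i\ge2$, the scheme of lines is nonempty and connected \cite[Th\'eor\`eme 2.1]{DM}. Finally $\Pic Y=\ZZ\cdot\cO(1)$, so the degree map is bijective.
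\end{proof}

\end{document}
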